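\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eu}{\mathrm{e}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ram}{ram}
\DeclareMathOperator{\rd}{rd}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\dlog}{dlog}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

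\title{Large Galois orbits for a positive proportion of dessins d'enfants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for large $d$, more than $63$ percent of all dessins d'enfants of degree $d$ have a Galois orbit with more than $d^{19/80}$ elements. The proof rests on a limit law: a given place above a prime $p$ with $d/2<p\leq d$ is ramified in the field of moduli of a random dessin with probability tending to $1-1/\eu$. We show that this is also the limiting probability of bad reduction, and that bad reduction almost always forces a large ramification index. As applications, we bound from below the Galois orbits of almost all one-face dessins of prime degree, and we show that the logarithm of the root discriminant of the field of moduli grows at least linearly in $d$ on average.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

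We show that the absolute Galois group of $\Q$ moves most dessins d'enfants in orbits whose size is at least a power of the degree. We obtain this by determining how often a large prime ramifies in the field of moduli.

\subsection{A lower bound for Galois orbits}
A \emph{dessin} of degree $d$ is an isomorphism class of connected covers $X\to\PP^1_{\Qbar}$ of degree $d$ which are unramified outside $\{0,1,\infty\}$. Let $\cD_d$ be the set of these classes. It has about $d!$ elements, and a typical element has genus about $d/2$. The group $\Gal(\Qbar/\Q)$ acts on $\cD_d$. The stabilizer of a dessin $D$ fixes a number field $\Q(D)$, the \emph{field of moduli}, and $[\Q(D):\Q]$ is the size of the orbit of $D$.

By Belyi's theorem \cite{Belyi}, the action on the union of the $\cD_d$ is faithful. Computations in small degree suggest that orbits tend to be as large as the ramification types and the monodromy group allow; see \cite{MSSV}. However, large orbits have been established only in special families. To our knowledge it was open whether the orbit size tends to infinity with $d$ on any positive proportion of $\cD_d$. Our main result settles this. Throughout, $\eu=2.718\ldots$ is the base of the natural logarithm.

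\begin{thm}\label{main}
For $d\geq 2$,
\[
\frac{\#\{D\in\cD_d : [\Q(D):\Q]>d^{19/80}\}}{\#\cD_d}\ \geq\ 1-\frac1\eu-O\Big(\frac{1}{\sqrt{\log d}}\Big).
\]
\end{thm}

Note that $1-1/\eu>0.632$. We expect the proportion to tend to $1$, and the typical orbit to be far larger than any power of $d$. We prove neither of these statements.

\subsection{Ramification at a large prime}
Fix an embedding $\Qbar\to\Qbar_p$ for each prime $p$. Let $r_p(D)$ be the ramification index of the induced place of $\Q(D)$. Equivalently, $r_p(D)$ is the size of the orbit of $D$ under the inertia group. If $D$ has good reduction at this place, then $r_p(D)=1$. In particular, $r_p(D)=1$ for $p>d$; this is due to Beckmann \cite{Beckmann}. A dessin with bad reduction can still have $r_p(D)=1$, as the map $x\mapsto x^p$ shows. The following theorem says that this is rare when $p$ is large.

\begin{thm}\label{local}
Let $p$ be an odd prime with $d/2<p\leq d$, and put $m=d-p$. Let $D$ be uniformly distributed in $\cD_d$.
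\begin{enumerate}
\item The probability that $D$ has good reduction at the chosen place above $p$ is $1/\eu+O(1/\sqrt{\log d})$.
\item For every integer $J\geq1$, the probability that $D$ has bad reduction and $r_p(D)\leq J$ is
\[
O\bigg(\frac{J^2}{d}\exp\Big(4J\sqrt{\frac{m+1}{p-1}}\Big)\bigg).
\]
\end{enumerate}
In particular, $r_p(D)>1$ with probability $1-1/\eu+O(1/\sqrt{\log d})$.
\end{thm}

Thus the constant in Theorem \ref{main} is the best that ramification at one such prime can give. The exponent $19/80$ comes from the known bounds for gaps between primes. It can be replaced by any number less than $1/2$ when $d$ is prime.

\begin{rem}
Raynaud \cite{Raynaud} proved a partial converse to Beckmann's theorem. If $p$ exactly divides the order of the monodromy group, then bad reduction implies that the ramification index is at least the number of conjugacy classes of elements of order $p$. A typical dessin has monodromy group $A_d$ or $S_d$, and for $p>d/2$ this number is then at most two. Under Raynaud's hypothesis, Wewers \cite{Wewers} showed that the ramification is tame, and expressed its index in terms of the stable reduction. Lower bounds for the ramification index are known for plane trees of special types; see Zapponi \cite{Zap1}, \cite{Zap2} and Kochetkov \cite{Kochetkov}. None of these results says what the stable reduction of a typical dessin looks like.
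\end{rem}

\subsection{Outline of proof}
In Section \ref{sec:different} we study the different of a cover of degree less than $2p$ as a function on the Berkovich line. In characteristic zero this attaches to a cover with bad reduction an integer $j$, its \emph{slope} at $0$ (Proposition \ref{structure}). In characteristic $p$ it shows that tame covers with four branch points stay tame when two branch points collide (Proposition \ref{degeneration}).

In Section \ref{sec:good} we prove Theorem \ref{local}(1). By Proposition \ref{degeneration}, the count of tame three-point covers commutes with an explicit operator on class functions of $S_d$. This operator has an eigenvector which is close to the constant function $1$ in mean square, but whose value at the identity is close to $\eu$.

In Section \ref{sec:tails} we prove Theorem \ref{local}(2). If $j$ does not divide $r_p(D)$, then a certain cover in characteristic $p$, the \emph{tail} of $D$, has an extra symmetry. We show that symmetric tails are rare (Proposition \ref{symmetric}) and that small slopes are rare (Proposition \ref{small}). Both proofs replace the tail of a cover by other tails, and compare the number of covers obtained in this way with the known total.

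Tails and their description go back to Raynaud and Wewers. From Bouw and Osserman \cite{BO} we take the idea of comparing with ramification types containing a $p$-cycle, for which every cover has bad reduction.

\subsection{Dessins with one face}
A dessin has \emph{one face} if it is totally ramified over $\infty$. In prime degree our method applies to almost all such dessins, with no restriction on the genus.

\begin{thm}\label{oneface}
Let $p$ be an odd prime and let $J\geq1$ be an integer. Among the dessins of degree $p$ with one face, the proportion with $r_p(D)\leq J$ is $O(J^2/p)$. In particular, for every $\epsilon>0$, almost all of them satisfy $[\Q(D):\Q]\geq p^{1/2-\epsilon}$.
\end{thm}

\subsection{Discriminants}
Let $\rd(L)=|\mathrm{disc}\,L|^{1/[L:\Q]}$ denote the root discriminant of a number field $L$.

\begin{cor}\label{disc}
As $d\to\infty$,
\[
\frac{1}{\#\cD_d}\sum_{D\in\cD_d}\log\rd(\Q(D))\ \geq\ \Big(1-\frac1\eu-o(1)\Big)\frac d2 .
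\]
\end{cor}

\subsection*{Conventions}
All implied constants are absolute. From now on $d=p+m$ with $p$ an odd prime and $0\leq m<p$, and $k$ is an algebraic closure of $\F_p$. We may and do assume that $p$ is large.

A \emph{cover} is a finite generically \'etale morphism from a smooth projective curve to $\PP^1$; the curve need not be connected. The \emph{mass} of a set of isomorphism classes of covers is the sum of $1/\#\Aut(f)$ over its elements. The \emph{type} of a cover at a point is the partition formed by the ramification indices above that point.

We identify partitions of $d$ with conjugacy classes of $S_d$. We write $z_\lambda$ for the order of the centralizer of an element of $\lambda$, and $\ram(\lambda)$ for $d$ minus the number of parts. A partition is \emph{singular} if it has a part equal to $p$, and \emph{regular} otherwise.

A \emph{three-point cover} is a cover unramified outside $\{0,1,\infty\}$. Let $N(\lambda,\mu,\nu)$ be the mass of the three-point covers in characteristic zero of types $\lambda,\mu,\nu$ at $0,1,\infty$. It equals $1/d!$ times the number of triples in $\lambda\times\mu\times\nu$ with product $1$. Hence it is symmetric, and
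\begin{equation}\label{total}
\sum_\mu N(\lambda,\mu,\nu)=\frac{d!}{z_\lambda z_\nu}.
\end{equation}
The \emph{random cover} is the three-point cover with monodromy $(\sigma_0,\sigma_1,\sigma_\infty)$, where $\sigma_0,\sigma_1\in S_d$ are independent and uniform and $\sigma_\infty=(\sigma_0\sigma_1)^{-1}$. The probability of a set of covers is its mass divided by $d!$.

\section{The different of a cover of degree less than $2p$}\label{sec:different}

In this section we describe where a cover of degree $d$ is wildly ramified on the Berkovich line. The assumption $d<2p$ ensures that only one sheet is involved at each point.

\subsection{The different function}
Let $K$ be either the fraction field of the Witt ring $W(k)$ or the field $k((\varepsilon))$. Let $v$ be the valuation on an algebraic closure $\Kbar$, so that $v(p)=1$ in the first case and $v(p)=\infty$ in the second. Let $f:X\to\PP^1$ be a cover of degree $d$ over $\Kbar$. In the second case we assume that $f$ is tame.

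We work with Berkovich spaces over the completion of $\Kbar$. Let $t$ be the coordinate on $\PP^1$, and let $\zeta_s$ be the point given by the disc $v(t)\geq s$. Lengths are normalized so that $\zeta_s$ and $\zeta_{s'}$ have distance $|s-s'|$.

A point $\zeta\in\PP^1$ of type 2 is \emph{wild} if the residue field extension at some point $\tilde\zeta$ above it is inseparable. In that case $\tilde\zeta$ is unique, and the extension is purely inseparable of degree $p$. Choose an affine coordinate $t_\zeta$ on $\PP^1$ which reduces to a coordinate at $\zeta$. Choose a rational function $u$ on $X$ whose reduction at $\tilde\zeta$ is the $p$-th root of the reduction of $t_\zeta$. We let $\delta(\zeta)>0$ be the valuation of $dt_\zeta/du$ at $\tilde\zeta$. If $\zeta$ is not wild, we put $\delta(\zeta)=0$.

A direction $b$ at $\zeta$ determines an open disc $D_b$. The preimage of a thin annulus in $D_b$ adjacent to $\zeta$ is a disjoint union of annuli, which we call the \emph{ends} over $b$. If $\zeta$ is wild, then exactly one of them has degree $p$.

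The function $\delta$ is the additive form of the different function of Cohen, Temkin and Trushin. We use the following three facts; see \cite[Section 4.1 and Theorem 6.2.7]{CTT}.

\begin{itemize}
\item[(D1)] On every segment without points of type 1, the function $\delta$ extends to a continuous piecewise linear function, with breaks only at points of type 2. We define $j(b)$ to be $-p$ times the slope of $\delta$ in the direction $b$.
\item[(D2)] If there is no end of degree $p$ over $b$, then $\delta$ vanishes near $\zeta$ in the direction $b$. If there is one, with coordinate $w$, then there $\delta$ is the valuation of $\dlog t_b/\dlog w$, where $t_b$ is a coordinate on $D_b$. In particular, on a segment leading to a point of $\PP^1(\Kbar)$, the function $\delta$ is eventually $v(p)$ if the type at that point is singular, and eventually $0$ otherwise.
\item[(D3)] (Riemann--Hurwitz.) Let $U$ be a component of $f^{-1}(D_b)$ containing an end of degree $p$. Suppose that $U$ has degree $n$, genus $g$ and $s$ ends, and that the ramification divisor of $f$ has degree $R$ on $U$. Then
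\[
j(b)=n-R+2g-2+s\ \geq\ p-1-R .
\]
\end{itemize}

\subsection{Wild points}
Let $\zeta$ be wild, and let $c\in\Kbar$ have valuation $\delta(\zeta)$. The reduction $\eta$ of $c^{-1}dt_\zeta$ is a non-zero rational differential on the residue curve at $\tilde\zeta$. This curve is a projective line with coordinate $u$, and its points correspond to the directions at $\zeta$.

\begin{lem}\label{eta}
Let $\zeta$ be wild.
\begin{enumerate}
\item We have $\ord_b\eta=p-1-j(b)$ for $b\neq\infty$, and $\ord_\infty\eta=-p-1-j(\infty)$. Consequently
\begin{equation}\label{balance}
\sum_b\big(p-1-j(b)\big)=2p-2 .
\end{equation}
\item We have $\delta(\zeta)\leq v(p)$. If the inequality is strict, then $\eta$ is exact.
\item If $D_b$ contains no branch point, then $j(b)\geq p-1$.
\end{enumerate}
\end{lem}

The inequality in (2) is a case of Lenstra's bound for the different with imperfect residue fields \cite[Proposition 4.1.1]{Jav}. For the exactness statement see also \cite{BT}. We include the short proof.

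\begin{proof}
Let $w$ be a coordinate on the end of degree $p$ over $b$, with $v(w)\to0$ at $\tilde\zeta$. By (D2), the valuation of $\dlog t_b/\dlog w$ is $\delta(\zeta)-j(b)v(w)$. Hence $c^{-1}dt_b$ reduces to a differential of order $p-1-j(b)$ in $w$. We can take for $t_b$ a translate of $t_\zeta$ if $b\neq\infty$, and $1/t_\zeta$ if $b=\infty$. This gives the orders in (1), and \eqref{balance} says that $\eta$ has degree $-2$.

Take $b\neq\infty$ and write $t_b=\sum a_iw^i$. The $a_i$ are integral and $a_p$ is a unit. The expansion of $\eta$ at $b$ is the reduction of $\sum c^{-1}ia_iw^{i-1}dw$. The coefficient with $i=p$ shows that $v(c)\leq v(p)$. If $v(c)<v(p)$, then all terms with $p\mid i$ reduce to zero. So the Cartier operator kills $\eta$, and $\eta$ is exact.

Part (3) is (D3) with $R=0$.
\end{proof}

\begin{lem}\label{notexact}
Let $\omega$ be a differential on $\PP^1_k$ with divisor $nP-\sum_{i=1}^sn_iP_i$, where the points are distinct, $0\leq n\leq p-1$, $s\geq2$ and all $n_i\geq1$. Then $\omega$ is not exact.
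\end{lem}
\begin{proof}
Put $P$ at infinity. We have $\sum n_i=n+2$, so every $n_i$ is at most $p$. Suppose that $\omega$ is exact. Then its residues vanish, and we can integrate its partial fraction expansion term by term. This gives $\omega=dh$ with $h(P)=0$ and $\deg h\leq\sum(n_i-1)\leq n$. On the other hand, the order of $h$ at $P$ is either $n+1$ or a positive multiple of $p$. In both cases it exceeds $n$, which is a contradiction.
\end{proof}

\begin{lem}\label{three}
Let $\zeta$ be wild, and let $b_0,b_1,b_\infty$ be distinct directions at $\zeta$ whose discs contain all branch points. Suppose that $j(b_i)\geq0$ for $i=0,1,\infty$. Then $j(b_0)+j(b_1)+j(b_\infty)\leq p-1$ and $\delta(\zeta)=v(p)$.
\end{lem}
\begin{proof}
The inequality follows from \eqref{balance} and Lemma \ref{eta}(3). Choose coordinates so that $b_i$ is the point $u=i$. The differential $u^{-p}\eta$ has poles of orders $j(b_0)+1$ and $j(b_\infty)+1$ at $0$ and $\infty$. It has order $p-1-j(b_1)$ at $1$, and no zero elsewhere. By Lemma \ref{notexact} it is not exact. Hence $\eta$ is not exact, and Lemma \ref{eta}(2) gives $\delta(\zeta)=v(p)$.
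\end{proof}

\subsection{Three-point covers in characteristic zero}
Let $K$ have characteristic zero and let $f$ be a three-point cover. The next proposition is the part of the structure theory of \cite{Raynaud} and \cite[Theorem 2]{Wewers} that we need.

\begin{prop}\label{structure}
Let $f$ have types $\lambda,\mu,\nu$.
\begin{enumerate}
\item If $\zeta_0$ is not wild, then $\lambda,\mu,\nu$ are regular.
\item Suppose that $\zeta_0$ is wild, and let $j$ be the value of $j(b)$ for the direction from $\zeta_0$ to $0$. Then $0\leq j\leq\min(p-1,\ram(\nu))$, and
\[
\delta(\zeta_s)=\max(0,\,1-js/p)\qquad(s\geq0).
\]
Moreover, $j=0$ if and only if $\lambda$ is singular.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\zeta_s$ be wild with $s>0$, and let $b_0,b_\infty$ be the directions towards $0$ and $\infty$. By \eqref{balance},
\begin{equation}\label{kink}
-j(b_\infty)=j(b_0)+a,\qquad\text{where}\quad a=\sum_{b\neq b_0,b_\infty}\big(j(b)-p+1\big)\geq0 .
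\end{equation}
Thus $s\mapsto\delta(\zeta_s)$ is convex wherever it is positive. Being non-negative, it is convex on $[0,\infty)$. Being bounded, it is non-increasing. The same holds on the segments from $\zeta_0$ to $1$ and to $\infty$. Together with (D2), this proves (1).

Suppose that $\zeta_0$ is wild. We have just seen that Lemma \ref{three} applies at $\zeta_0$. It gives $\delta(\zeta_0)=1$ and $j+j_\infty\leq p-1$, where $j_\infty\geq 0$ belongs to the direction from $\zeta_0$ to $\infty$. By (D3) we have $j_\infty\geq p-1-\ram(\nu)$. This proves the bounds for $j$.

If $j=0$, then $\delta(\zeta_s)$ is constant, since it is convex and non-increasing. Let $j>0$, and let $\zeta_s$ be wild with $s>0$. Then $\delta(\zeta_s)<1$, so the differential $\eta$ at $\zeta_s$ is exact. By convexity, $0\leq j(b_0)\leq-j(b_\infty)\leq p-1$. Choose $u$ so that $b_0=0$ and $b_\infty=\infty$. Then $u^{-p}\eta$ has a pole at $0$, order $-j(b_\infty)-1$ at $\infty$, and no zero elsewhere. If $a>0$, it has a second finite pole, which contradicts Lemma \ref{notexact}. So $a=0$ in \eqref{kink}, and $\delta(\zeta_s)$ is linear until it reaches $0$. The last assertion follows from (D2).
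\end{proof}

In case (2) we call $j$ the \emph{slope} of $f$, and $f$ has bad reduction. In case (1), purity and Abhyankar's lemma show that $f$ extends to a tame cover of the projective line over a valuation ring; that is, $f$ has good reduction.

Tame three-point covers over $k$ lift uniquely to $W(k)$; see \cite{GM}. So a cover with good reduction is fixed by $\Gal(\Kbar/K)$. Moreover, the mass $G(\lambda,\mu,\nu)$ of the covers with good reduction of types $\lambda,\mu,\nu$ equals the mass of the tame three-point covers over $k$ of these types.

\subsection{Four-point covers in characteristic $p$}
Let $K=k((\varepsilon))$. For pure-cycle covers of degree $p$ and genus zero, cases of the following proposition were proved in \cite[Theorem 1.3]{BO}.

\begin{prop}\label{degeneration}
Let $\lambda,\rho,\mu,\nu$ be regular partitions of $d$. The mass of the covers over $\Kbar$ of types $\lambda,\rho,\mu,\nu$ at $0,\varepsilon,1,\infty$, unramified elsewhere, equals
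\[
\sum_{\sigma\ \mathrm{regular}}G(\lambda,\rho,\sigma)\,z_\sigma\,G(\sigma,\mu,\nu).
\]
\end{prop}
\begin{proof}
Let $f$ be such a cover and let $\Gamma$ be the convex hull of the four points. By (D2), $\delta$ vanishes near the four leaves of $\Gamma$. If it does not vanish on all of $\Gamma$, it attains a positive maximum at some point $\zeta\in\Gamma$ of type 2. At most three directions at $\zeta$ lie in $\Gamma$, and they satisfy $j(b)\geq0$. Adding a third direction if necessary, we obtain from Lemma \ref{three} that $\delta(\zeta)=v(p)=\infty$. This is absurd.

So $\delta=0$ on $\Gamma$. After a finite extension of $K$, the normalization in $X$ of the stable model of $(\PP^1;0,\varepsilon,1,\infty)$ is therefore \'etale at the generic points of the special fibre. It is tame along the four sections. By logarithmic purity \cite[Theorem B]{Mochizuki}, it is a tame admissible cover.

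By the deformation theory of such covers \cite{WewersAdm}, giving $f$ is now equivalent to giving a tame three-point cover of each of the two components, together with an identification of their local monodromy at the node. If this monodromy has type $\sigma$ on both sides, there are $z_\sigma$ identifications.
\end{proof}

\section{The probability of good reduction}\label{sec:good}

Our goal here is to compute the probability that the random cover has good reduction. We do not need the individual numbers $G(\lambda,\mu,\nu)$, but only one weighted sum of them.

\subsection{Class functions}\label{sec:class}
Let $V$ be the space of real class functions on $S_d$, with the inner product $\langle F,F'\rangle=\sum_\lambda F(\lambda)F'(\lambda)/z_\lambda$. Define a self-adjoint operator $\Omega$ on $V$ by
\[
(\Omega F)(g)=\sum_{\tau}F(g\tau),
\]
where $\tau$ runs over the transpositions.

We recall some standard facts; see \cite{JK}. The irreducible character $\chi^\gamma$ is an eigenvector of $\Omega$, and its eigenvalue is the sum of the contents of the boxes of $\gamma$. This eigenvalue is $\binom d2$ for the trivial character, and at most $\binom d2-d$ for all others.

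For a partition $\kappa$ of $m$, there are exactly $p$ partitions $\gamma$ obtained by adding a rim hook of length $p$ to $\kappa$. They form the \emph{block} of $\kappa$. Different $\kappa$ have disjoint blocks, and the $p$ eigenvalues of $\Omega$ on a block are distinct.

For $\gamma$ in the block of $\kappa$, let $\varphi_\gamma$ be $\chi^\gamma$ times the sign of the hook. By the Murnaghan--Nakayama rule, $\varphi_\gamma((p)\cup\alpha)=\chi^\kappa(\alpha)$, and the sum $S_\kappa$ of the $\varphi_\gamma$ over the block vanishes on regular classes. The functions $S_\kappa$ form a basis of the space of functions supported on singular classes.

The trivial character lies in the block of $\kappa=(m)$. The largest content in a rim hook added to $(m)$ is either $d-1$ or an element of $\{-1,0,\ldots,p-2\}\setminus\{m-1\}$. Put
\[
\cN=\{m+1,\ldots,d\}\setminus\{p\}.
\]
We can then label the functions $\varphi_\gamma$ in this block as $\varphi_n$, for $n\in\{0\}\cup\cN$, in such a way that
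\begin{equation}\label{block}
\varphi_0=1,\qquad \Omega\varphi_n=\Big(\binom d2-pn\Big)\varphi_n .
\end{equation}
The $\varphi_n$ are orthonormal, and they take the value $1$ on every singular class.

Let $V'\subset V$ be the space of functions vanishing on singular classes. Let $\Omega'$ be the operator on $V'$ obtained by composing $\Omega$ with the orthogonal projection onto $V'$.

\subsection{An eigenvector}

\begin{lem}\label{eigen}
The operator $\Omega'$ has a simple eigenvalue with an eigenvector $\psi$ such that
\[
\|\psi-1\|^2=O(1/\log p),\qquad \psi(1^d)=\eu+O(1/\log p).
\]
\end{lem}
\begin{proof}
The equation $\sum_{n\in\{0\}\cup\cN}1/(\xi-n)=0$ has $p-1$ distinct real roots. For each root $\xi$, the function
\[
\psi_\xi=\sum_{n\in\{0\}\cup\cN}\frac{\xi}{\xi-n}\,\varphi_n
\]
lies in $V'$. By \eqref{block} we have $(\Omega-\binom d2+p\xi)\psi_\xi=p\xi S_{(m)}$. So $\psi_\xi$ is an eigenvector of $\Omega'$ with eigenvalue $\binom d2-p\xi$. These $p-1$ vectors span the part of $V'$ belonging to the block of $(m)$. Their orthogonal complement in $V'$ is orthogonal to the trivial character. On it, all eigenvalues of $\Omega'$ are at most $\binom d2-d$.

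Now let $\xi\in(0,m+1)$ be the smallest root, and put $\psi=\psi_\xi$. Write $q_n=\xi/(n-\xi)$ and $H=\sum_{n\in\cN}1/n$. Then
\[
\psi=1-\sum_{n\in\cN}q_n\varphi_n,\qquad \sum_{n\in\cN}q_n=1,\qquad \xi\leq\frac1H .
\]
For $p\geq11$ we have
\[
H-\frac pd=\sum_{n=m+1}^d\Big(\frac1n-\frac1d\Big)-\frac1p\ \geq\ \frac{p(p-1)}{2d^2}-\frac1p>0 .
\]
Hence $p\xi<d$, and the eigenvalue of $\psi$ is simple. Furthermore,
\[
(m+1)H\ \geq\ (m+1)\log\Big(1+\frac p{m+1}\Big)-1\ \geq\ \log p-1 .
\]
Therefore $0<q_n\leq1/(\log p-2)$ for all $n\in\cN$, and $\|\psi-1\|^2=\sum q_n^2=O(1/\log p)$.

It remains to evaluate $\psi$ at the identity. A product of at most $p-2$ transpositions is regular. So $\Omega^iS_{(m)}$ vanishes at the identity for $i\leq p-2$. By \eqref{block}, this means that $\sum_n\varphi_n(1^d)n^i=0$ for $0\leq i\leq p-2$. The rational function $\sum_n\varphi_n(1^d)/(x-n)$ thus vanishes to order $p$ at infinity. It has $p$ simple poles and residue $1$ at $0$, so it equals $x^{-1}\prod_{n\in\cN}(1-x/n)^{-1}$. Putting $x=\xi$, we find
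\[
\psi(1^d)=\prod_{n\in\cN}(1+q_n)=\exp\Big(1+O\Big(\sum q_n^2\Big)\Big).\qedhere
\]
\end{proof}

\subsection{The limit law}

\begin{prop}\label{good}
The random cover has good reduction with probability $1/\eu+O(1/\sqrt{\log p})$.
\end{prop}
\begin{proof}
Define $\Phi\in V'\otimes V'\otimes V'$ by $\Phi(\lambda,\mu,\nu)=z_\lambda z_\mu z_\nu G(\lambda,\mu,\nu)/d!$. We first show that applying $\Omega'$ to $\Phi$ gives the same result in each of the three variables.

Let $\tau$ denote the class of transpositions. A three-point cover of types $\lambda,\tau,\sigma$ is a disjoint union of cyclic covers and of one cover which, in suitable coordinates, is $x\mapsto x^a(x-1)^b$. If $\lambda$ and $\sigma$ are regular, then $a$, $b$, $a+b$ and the degrees of the cyclic covers are prime to $p$, so this cover has good reduction. Hence
\[
z_\lambda G(\lambda,\tau,\sigma)=z_\lambda N(\lambda,\tau,\sigma),
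\]
which is the number of transpositions taking a fixed element of $\lambda$ into $\sigma$.

For regular $\lambda,\mu,\nu$, let $M$ be the mass of the covers over an algebraic closure of $k(\varepsilon)$ of types $\lambda,\tau,\mu,\nu$ at $0,\varepsilon,1,\infty$, unramified elsewhere. By Proposition \ref{degeneration}, applying $\Omega'$ to $\Phi$ in the first variable gives $z_\lambda z_\mu z_\nu M/d!$. Completing $k(\varepsilon)$ at $\varepsilon=1$ and at $\varepsilon=\infty$ instead, we get the same value for the other two variables. This proves the claim.

Pair $\Phi$ with $\psi$ in the first variable. The result is an eigenvector of $\Omega'$ in each remaining variable, with the eigenvalue of $\psi$. That eigenvalue is simple, so the result is $c\,\psi\otimes\psi$ for some constant $c$. Connected tame covers branched over two points are cyclic. Hence $\Phi(\lambda,\mu,1^d)$ equals $z_\lambda$ if $\lambda=\mu$ is regular, and $0$ otherwise. Evaluating at $\nu=1^d$, we obtain $c=1/\psi(1^d)$. Therefore
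\[
\frac1{d!}\sum_{\lambda,\mu,\nu}G(\lambda,\mu,\nu)\psi(\lambda)\psi(\mu)\psi(\nu)
=\langle\Phi,\psi\otimes\psi\otimes\psi\rangle=\frac{\|\psi\|^4}{\psi(1^d)}=\frac1\eu+O\Big(\frac1{\log p}\Big).
\]
The left side differs from the probability of good reduction by at most the expectation of $|\psi(\sigma_0)\psi(\sigma_1)\psi(\sigma_\infty)-1|$. The three permutations are uniform and pairwise independent. By the Cauchy--Schwarz inequality, this expectation is at most $\|\psi-1\|(1+\|\psi\|+\|\psi\|^2)$. Lemma \ref{eigen} completes the proof.
\end{proof}

\section{Ramification in the case of bad reduction}\label{sec:tails}

We now show that a cover with bad reduction almost always has a long orbit under inertia. In this section $K$ is the fraction field of $W(k)$. For a three-point cover $f$, connected or not, $r_p(f)$ denotes the size of the orbit of its isomorphism class under $\Gal(\Kbar/K)$.

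\subsection{Tails}
Let $F=k((1/y))$. A separable extension of $F$ of degree $p$ has \emph{slope} $j$ if its different has exponent $p-1+j$. Always $j\geq1$. A tame base change of degree $n$ multiplies the slope by $n$.

\begin{lem}\label{localext}
Let $E_0/F$ have degree $p$ and slope $j\leq p-1$, and let $x^{p-1}=y$. Then $E_0(x)/F(x)$ is given by an equation $w^p-w=cx^j$, and the class of $c$ in $k^\times/\F_p^\times$ is a complete invariant of $E_0$. The order $a_j$ of $\Aut(E_0/F)$ is $1$ for $j<p-1$, and $p$ for $j=p-1$.
\end{lem}
\begin{proof}
The Galois closure of $E_0$ has a solvable group, which is therefore contained in $\Z/p\rtimes\F_p^\times$. So $E_0(x)/F(x)$ is cyclic of degree $p$, with conductor $j$. Its Artin--Schreier class is represented by a unique polynomial $\sum_{i=1}^jc_ix^i$ up to $\F_p^\times$, and $c_j\neq0$. The $\F_p$-line spanned by this polynomial is stable under $\Gal(F(x)/F)$. Hence all exponents which occur are congruent modulo $p-1$, and only $i=j$ occurs.

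The field $E_0$ is the fixed field of a complement of $\Z/p$ in $\Gal(E_0(x)/F)$, and all complements are conjugate. Finally, $E_0/F$ is Galois if and only if $\Gal(F(x)/F)$ fixes $cx^j$, that is, if and only if $j=p-1$.
\end{proof}

Let $\alpha$ be a partition of $m$ and let $1\leq j\leq p-1$. An \'etale $F$-algebra $E$ has \emph{type} $(j,\alpha)$ if it is the product of a field of degree $p$ and slope $j$, its \emph{wild factor}, and of fields whose degrees are the parts of $\alpha$. Then $\#\Aut(E)=a_jz_\alpha$. By Lemma \ref{localext}, any two algebras of the same type become isomorphic after rescaling $y$.

\begin{defn}
A \emph{tail} is a cover $A\to\PP^1_k$ of degree less than $2p$ which is \'etale outside $\{0,\infty\}$ and tame over $0$, and which has a point over $\infty$ of ramification index $p$ and slope at most $p-1$. The connected component containing this point is the \emph{wild component}. An \emph{$E$-framing} of $A$ is an isomorphism between $E$ and the \'etale $F$-algebra defined by $A$ at $\infty$. The tail is \emph{symmetric} if its wild component has an automorphism which covers $y\mapsto\omega y$ for some $\omega\neq1$ in $k^\times$.
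\end{defn}

Let $E$ have type $(j,\alpha)$. We write $T(\lambda;j,\alpha)$ for the number of isomorphism classes of $E$-framed tails of type $\lambda$ at $0$. We write $T^{\mathrm{sym}}(j,\alpha)$ for the number of isomorphism classes of symmetric $E$-framed tails, of any type at $0$. By rescaling $y$, we see that these numbers depend only on the type of $E$. They are finite by Lemma \ref{bounds} below.

\subsection{The tail of a three-point cover}
Let $f:X\to\PP^1$ be a three-point cover with bad reduction and slope $j\geq1$. Fix $\pi_j\in\Kbar$ with $\pi_j^j=p$, and put $y=t/\pi_j^p$. Let $R$ be the valuation ring of a finite extension of $K(\pi_j)$ over which $f$ is defined. Let $\cX$ be the normalization in $X$ of the projective line over $R$ with coordinate $y$. We take $R$ so large that the special fibre of $\cX$ is reduced. Then $\cX$ is compatible with further extensions of $R$, which we allow without comment.

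The special fibre of this projective line corresponds to the point $\zeta_{p/j}$. By Proposition \ref{structure}, this point is not wild, and the type of $f$ at $0$ is regular. So purity and Abhyankar's lemma show that, over the completed ring $R\langle y\rangle$, the cover is tame along $y=0$ and \'etale elsewhere.

From $\zeta_{p/j}$ towards $\infty$, the function $\delta$ increases with slope $j/p$. By (D2), the normalized special fibre of $\cX$ has a point over $\infty$ of index $p$ and slope $j$. It is therefore a tail, which we call the \emph{tail of $f$}.

\begin{lem}\label{inertia}
If $j$ does not divide $r_p(f)$, then the tail of $f$ is symmetric.
\end{lem}
\begin{proof}
The character $\gamma\mapsto\gamma(\pi_j)/\pi_j$ maps $\Gal(\Kbar/K)$ onto the $j$-th roots of unity. The stabilizer of $f$ has index $r_p(f)$, so it is not contained in the kernel. Choose $\gamma$ in the stabilizer with $\gamma(\pi_j)\neq\pi_j$.

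There is a $\gamma$-linear automorphism of $X$ which fixes $t$. It multiplies $y$ by a non-trivial $j$-th root of unity, because $j$ is prime to $p$. As $\gamma$ acts trivially on $k$, it induces a $k$-linear automorphism of the tail which covers a non-trivial rotation. This automorphism preserves the wild component.
\end{proof}

The \emph{outer part} of $f$ is the base change $B$ of $\cX$ to $R[[1/y]]$. Reducing modulo the maximal ideal of $R$ and inverting $1/y$, we obtain from $B$ an \'etale $F$-algebra $E(B)$ of some type $(j,\alpha)$. The group $\Aut(B)$ embeds in $\Aut(E(B))$. The outer part determines the restriction of $f$ to the open disc $|y|>1$. This disc contains $1$, $\infty$ and $\zeta_0$, so $B$ determines the types of $f$ at $1$ and $\infty$.

Let $O(j,\alpha;\mu,\nu)$ be the sum of $1/\#\Aut(B)$ over the isomorphism classes of outer parts $B$ which come from covers of slope $j$ and of types $\mu,\nu$ at $1,\infty$, and for which $E(B)$ has type $(j,\alpha)$.

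\begin{prop}\label{factor}
Let $1\leq j\leq p-1$. The mass of the three-point covers of types $\lambda,\mu,\nu$ with bad reduction and slope $j$ is
\[
\sum_\alpha T(\lambda;j,\alpha)\,O(j,\alpha;\mu,\nu).
\]
The mass of those with types $\mu,\nu$ at $1,\infty$, slope $j$ and a symmetric tail is $\sum_\alpha T^{\mathrm{sym}}(j,\alpha)\,O(j,\alpha;\mu,\nu)$.
\end{prop}
\begin{proof}
Let $\mathcal O$ be the completion of $R[[1/y]][y]$ at the maximal ideal of $R$. It is a complete discrete valuation ring with residue field $F$. By formal patching (\cite{HS}, \cite{Pries}), giving a finite flat cover of $\PP^1_R$ is equivalent to giving such covers over $R\langle y\rangle$ and over $R[[1/y]]$, together with an isomorphism between them over $\mathcal O$.

Covers of $R\langle y\rangle$ which are tame along $y=0$ and \'etale elsewhere are equivalent, by reduction, to covers of $\mathbb A^1_k$ with the same property; see \cite{GM}. Finite \'etale $\mathcal O$-algebras are equivalent to finite \'etale $F$-algebras.

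Hence, for a fixed outer part $B$, every $E(B)$-framed tail $A$ patches with $B$ to a normal cover of $\PP^1_R$. Its generic fibre is a three-point cover with tail $A$ and outer part $B$. It has bad reduction and slope $j$, since these properties can be read off on the disc $|y|>1$. We obtain an equivalence between framed tails and three-point covers equipped with an isomorphism from their outer part to $B$.

Framed tails have no non-trivial automorphisms. So the mass of the covers with outer part isomorphic to $B$ is the number of framed tails divided by $\#\Aut(B)$. This also holds if we restrict to tails of type $\lambda$, or to symmetric tails. Now sum over $B$.
\end{proof}

\subsection{Symmetric tails are rare}
A single family of examples gives upper bounds for both factors in Proposition \ref{factor}.

\begin{lem}\label{bounds}
Let $1\leq j\leq p-1$, let $\alpha$ be a partition of $m$, and let $\nu$ be a partition of $d$. Then
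\[
\sum_\lambda T(\lambda;j,\alpha)\leq2a_jd^j,\qquad
\sum_\mu O(j,\alpha;\mu,\nu)\leq\frac{d!}{z_\nu z_\alpha}\Big(\frac{11}p\Big)^{j+1}.
\]
\end{lem}
\begin{proof}
Let $\lambda_j$ be the partition of $p$ into $j+1$ parts which differ by at most one. Each part is at least $p/(2j+2)$. The product of the factorials of the two multiplicities is at least $(j+1)!/2^{j+1}$. Thus $z_{\lambda_j}\geq(p/4\eu)^{j+1}\geq(p/11)^{j+1}$.

Consider a bicoloured plane tree in which one white vertex is joined to $j+1$ black vertices whose degrees are the parts of $\lambda_j$, and all other white vertices are leaves. It defines a three-point cover of degree $p$. After exchanging $1$ and $\infty$, its types are $\lambda_j$, $(p)$ and $(j+1,1^{p-j-1})$. By Proposition \ref{structure}, it has bad reduction and slope at most $j$. By (D3), applied with $R=p-j-1$, the slope is exactly $j$.

Take the disjoint union of this cover with cyclic covers branched at $0$ and $1$ whose degrees are the parts of $\alpha$. The result has degree $d$, and its algebra $E(B)$ has type $(j,\alpha)$. With $\mu_0=(p)\cup\alpha$ and $\nu_0=(j+1,1^{d-j-1})$, we conclude that
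\[
T(\lambda_j\cup\alpha;j,\alpha)\geq1,\qquad O(j,\alpha;\mu_0,\nu_0)\geq\frac1{a_jz_\alpha}.
\]
Proposition \ref{factor} and \eqref{total} now give
\[
\sum_\lambda T(\lambda;j,\alpha)\ \leq\ a_jz_\alpha\sum_\lambda N(\lambda,\mu_0,\nu_0)=\frac{a_j}{p}\cdot\frac{d!}{z_{\nu_0}}\ \leq\ \frac{a_jd^{j+1}}p\ \leq\ 2a_jd^j ,
\]
as well as
\[
\sum_\mu O(j,\alpha;\mu,\nu)\ \leq\ \sum_\mu N(\lambda_j\cup\alpha,\mu,\nu)\ \leq\ \frac{d!}{z_{\lambda_j}z_\alpha z_\nu}.\qedhere
\]
\end{proof}

For a partition $\nu$ of $d$, let $\Prob_\nu$ denote probability for the random cover conditioned on $\sigma_\infty\in\nu$. It is mass multiplied by $z_\nu/d!$.

\begin{prop}\label{symmetric}
For every $\nu$, we have
\[
\Prob_\nu(\text{bad reduction, positive slope and a symmetric tail})=O(1/p).
\]
\end{prop}
\begin{proof}
We first count connected tails of degree at most $d$ with a given wild factor of slope $i\leq p-2$. An automorphism of such a tail is determined by its action on the wild factor, so it is trivial. Hence a connected tail whose algebra at $\infty$ has type $(i,\alpha)$ has $z_\alpha$ non-isomorphic framings. We apply Lemma \ref{bounds} in each degree $n$ with $p\leq n\leq d$. Since $\sum_{\alpha\vdash n-p}1/z_\alpha=1$, the number of these tails is at most
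\begin{equation}\label{connected}
\sum_{n=p}^d\ \sum_{\alpha\vdash n-p}\frac{2d^i}{z_\alpha}\ \leq\ 2d^{i+1}.
\end{equation}

Next, let $W$ be a connected symmetric tail of slope $j$. After taking a power of the symmetry, we have an automorphism $\rho$ of $W$ covering a rotation of prime order $\ell\neq p$. Then $\rho^\ell$ is a deck transformation, and so has order $1$ or $p$. Replacing $\rho$ by $\rho^p$, we may assume that $\rho$ has order $\ell$.

The quotient $W'=W/\langle\rho\rangle$ is a cover of the line with coordinate $y^\ell$, of the same degree as $W$, and $W$ is its normalized pull-back. It is \'etale outside $\{0,\infty\}$, tame over $0$ and wild over $\infty$. So $\ell$ divides $j$, and $W'$ is a connected tail of slope $j/\ell$. By Lemma \ref{localext}, the wild factor of $W'$ is determined by that of $W$. It follows from \eqref{connected} that there are at most $2jd^{j/2+1}$ connected symmetric tails of degree at most $d$ with a given wild factor of slope $j$, and none if $j=1$.

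A tail $A$ is the disjoint union of its wild component and of cyclic covers. The unions of cyclic covers of a given total degree less than $p$ have mass $1$. If the algebra of $A$ at $\infty$ is isomorphic to $E$, of type $(j,\alpha)$, then $A$ has $a_jz_\alpha/\#\Aut(A)$ non-isomorphic $E$-framings. Therefore
\[
\sum_\alpha\frac{T^{\mathrm{sym}}(j,\alpha)}{z_\alpha}\ \leq\ 2a_j\,j\,d^{j/2+1}.
\]
By Proposition \ref{factor}, Lemma \ref{bounds} and the inequality $d<2p$, the probability in question is at most
\[
\sum_{j=2}^{p-1}2a_j\,j\,d^{j/2+1}\Big(\frac{11}p\Big)^{j+1}\ \leq\ 44\sum_{j=2}^{p-1}a_j\,j\Big(\frac{242}p\Big)^{j/2}=O(1/p).\qedhere
\]
\end{proof}

\subsection{Small slopes are rare}
We do not know the numbers $T(\lambda;j,\alpha)$, but we can determine the spaces which they span. For $j\geq1$, define $F_{j,\alpha}\in V$ by $F_{j,\alpha}(\lambda)=z_\lambda T(\lambda;j,\alpha)$. Let $F_{0,\alpha}$ be the indicator function of the class $(p)\cup\alpha$. For $0\leq J\leq p-1$, let $\cT_J$ be the span of the $F_{j,\alpha}$ with $0\leq j\leq J$ and $\alpha\vdash m$.

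\begin{lem}\label{span}
The space $\cT_J$ is spanned by the functions $\Omega^iS_\kappa$ with $0\leq i\leq J$ and $\kappa\vdash m$. In particular, for every $\Psi\in\cT_J$ there is a polynomial $P$ of degree at most $J$ such that $\langle\Psi,\varphi_n\rangle=P(n)$ for all $n\in\{0\}\cup\cN$.
\end{lem}
\begin{proof}
Let $\mu$ be singular and let $\ram(\nu)\leq J$. By Proposition \ref{structure}, every cover of types $\lambda,\mu,\nu$ has bad reduction and slope at most $J$. So Proposition \ref{factor} shows that the function $\lambda\mapsto z_\lambda N(\lambda,\mu,\nu)$ agrees on regular classes with a linear combination of the $F_{j,\alpha}$ with $1\leq j\leq J$. Since $\cT_J$ contains all functions supported on singular classes, this function lies in $\cT_J$.

A product of $i$ transpositions lies in a class $\nu$ with $\ram(\nu)\leq i$. Hence $\Omega^i$ applied to the indicator function of $\mu$ is a linear combination of the functions just considered, provided that $i\leq J$. It follows that $\Omega^iS_\kappa\in\cT_J$ for $i\leq J$.

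These functions are linearly independent. Indeed, the blocks are disjoint, $\Omega$ has $p$ distinct eigenvalues on each block, and $S_\kappa$ has a non-zero component for each of them. Their number equals the number of generators $F_{j,\alpha}$ of $\cT_J$, so they span $\cT_J$. The last assertion follows from \eqref{block}.
\end{proof}

\begin{lem}\label{poly}
Let $J\geq1$ with $16J^2\leq p-1$, and put
\[
C_J=\frac{32J^2}{p-1}\exp\Big(4J\sqrt{\frac{m+1}{p-1}}\Big).
\]
Then $P(0)^2\leq C_J\sum_{n\in\cN}P(n)^2$ for every real polynomial $P$ of degree at most $J$.
\end{lem}
\begin{proof}
Let $M$ be the maximum of $|P|$ on the interval $[m+1,d]$, whose length is $L=p-1$. Markov's inequality \cite{Rivlin} gives $|P'|\leq2J^2M/L$ on this interval. So $|P|\geq M/2$ on a subinterval of length $L/(4J^2)$. That subinterval contains at least $L/(4J^2)-2\geq L/(8J^2)$ elements of $\cN$. Hence
\[
M^2\leq\frac{32J^2}L\sum_{n\in\cN}P(n)^2 .
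\]
By the extremal property of Chebyshev polynomials \cite{Rivlin}, and since $\operatorname{arcosh}(1+2x)\leq2\sqrt x$,
\[
|P(0)|\leq M\cosh\Big(J\operatorname{arcosh}\Big(1+\frac{2(m+1)}L\Big)\Big)\leq M\exp\Big(2J\sqrt{\frac{m+1}L}\Big).\qedhere
\]
\end{proof}

We define $C_J$ by the same formula for all $J\geq1$.

\begin{prop}\label{small}
For every $\nu$ and every $J\geq1$, we have
\[
\Prob_\nu(\text{bad reduction and slope in }\{1,\ldots,J\})\leq C_J .
\]
\end{prop}
\begin{proof}
We may assume that $16J^2\leq p-1$, since otherwise $C_J>1$. Put
\[
\Psi=\frac{z_\nu}{d!}\sum_{j=1}^J\sum_{\alpha,\mu}O(j,\alpha;\mu,\nu)\,F_{j,\alpha}\ \in\ \cT_J .
\]
By Proposition \ref{factor} and \eqref{total}, $\Psi(\lambda)$ is the probability of our event given that $\sigma_0\in\lambda$ and $\sigma_\infty\in\nu$. In particular $0\leq\Psi\leq1$.

Let $P$ be the polynomial given by Lemma \ref{span}. The probability to be bounded is $\langle\Psi,1\rangle=P(0)$. By Bessel's inequality,
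\[
\sum_{n\in\cN}P(n)^2\ \leq\ \langle\Psi,\Psi\rangle\ \leq\ \langle\Psi,1\rangle=P(0).
\]
Lemma \ref{poly} now gives $P(0)^2\leq C_JP(0)$.
\end{proof}

\begin{thm}\label{conditional}
For every partition $\nu$ of $d$ and every integer $J\geq1$,
\[
\Prob_\nu(\text{bad reduction and }r_p\leq J)=O(C_J).
\]
\end{thm}
\begin{proof}
Let $f$ have bad reduction and $r_p(f)\leq J$. By Proposition \ref{structure} and Lemma \ref{inertia}, either the type of $f$ at $0$ is singular, or its tail is symmetric, or its slope lies in $\{1,\ldots,J\}$. The first event has probability $1/p$, since $\sigma_0$ is uniform and independent of $\sigma_\infty$. The other two are bounded by Propositions \ref{symmetric} and \ref{small}. Finally, $1/p\leq C_J$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{local}]
By Dixon \cite[Lemmas 1 and 2]{Dixon}, a uniform pair in $S_d$ generates an intransitive group with probability $O(1/d)$, and a transitive imprimitive group with probability at most $d\,2^{-d/4}$. A connected cover has at most $d$ automorphisms. If it has a non-trivial one, then its monodromy group is imprimitive or cyclic of prime order. It follows that the distribution of the random cover and the uniform distribution on $\cD_d$ differ by $O(1/d)$ in total variation.

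Part (1) now follows from Proposition \ref{good}. Part (2) follows by averaging Theorem \ref{conditional} over $\nu$. For the last assertion, take $J=1$ and recall that good reduction implies $r_p=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Baker, Harman and Pintz \cite{BHP}, for large $d$ there is a prime $p$ with $d-d^{21/40}\leq p\leq d$. Take $J=\lfloor d^{19/80}\rfloor$. Then $J\sqrt{(m+1)/(p-1)}$ is bounded, so the probability in Theorem \ref{local}(2) is $O(d^{-21/40})$. By Theorem \ref{local}(1), the proportion of dessins with $r_p(D)>d^{19/80}$ is $1-1/\eu+O(1/\sqrt{\log d})$. We conclude because $[\Q(D):\Q]\geq r_p(D)$.
\end{proof}

\section{One-face dessins and discriminants}

We finish with the two applications stated in the introduction.

\begin{proof}[Proof of Theorem \ref{oneface}]
Take $d=p$ and $\nu=(p)$. Every cover of type $\nu$ at $\infty$ is connected, and has bad reduction by Proposition \ref{structure}. These covers have total mass $(p-1)!$. Only the cyclic ones have non-trivial automorphisms, and there are at most $p$ of those. So $\Prob_\nu$ differs from the uniform distribution on one-face dessins by $O(1/p)$.

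We may assume that $J\leq\sqrt p$. Since $m=0$, we then have $C_J=O(J^2/p)$, and Theorem \ref{conditional} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{disc}]
Let $\mathcal A\subset\cD_d$ be a Galois orbit, and let $L$ be the field of moduli of one of its elements. As a Galois set, $\mathcal A$ is the set of embeddings of $L$ in $\Qbar$. For a prime $\mathfrak p$ of $L$, let $e_{\mathfrak p}$ and $f_{\mathfrak p}$ be its ramification index and residue degree. The different has exponent at least $e_{\mathfrak p}-1$ at $\mathfrak p$. Thus
\[
\ord_p(\mathrm{disc}\,L)\ \geq\ \sum_{\mathfrak p\mid p}f_{\mathfrak p}(e_{\mathfrak p}-1)=\sum_{D\in\mathcal A}\Big(1-\frac1{r_p(D)}\Big).
\]
Summing over the orbits, we obtain
\[
\sum_{D\in\cD_d}\log\rd(\Q(D))\ \geq\ \sum_{d/2<p\leq d}\log p\sum_{D\in\cD_d}\Big(1-\frac1{r_p(D)}\Big).
\]
Apply Theorem \ref{local} with $J=\lfloor(\log d)/10\rfloor$. It shows that the inner sum is $(1-1/\eu+o(1))\,\#\cD_d$, uniformly in $p$. The prime number theorem completes the proof.
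\end{proof}

\end{document}
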